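\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{define}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}

\def\om{\omega}
\def\pp{\partial}
\def\na{\nabla}
\def\vt{\vartheta}
\def\R{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\ee{\mathbf{e}_2}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cE{\mathcal{E}}
\def\cZ{\mathcal{Z}}
\def\cX{\mathcal{X}}
\def\cP{\mathcal{P}}

\numberwithin{equation}{section}
\subjclass[2020]{35Q35, 35B44, 35R11, 76D03}
\keywords{Supercritical Boussinesq equations, finite time blow-up}

\begin{document}
\title[Blow-up for the dissipative 2D Boussinesq equations]{Blow-up for the smoothly forced 2D Boussinesq equations with dissipation of any order below one half}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
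We consider the 2D incompressible Boussinesq equations with viscosity $\nu\Lambda^\alpha$, thermal diffusion $\kappa\Lambda^\beta$ and forces that are smooth in space and time. For all $\nu,\kappa\ge0$ and all $\alpha,\beta<\frac12$ we construct a solution that starts from rest and blows up in finite time. For $\alpha=\beta$ this is the entire supercritical range $\alpha+\beta<1$. The temperature leaves every H\"older class, while $\|\na u\|_{L^\infty}$ is $O((T-t)^{-1-\varepsilon})$ for every $\varepsilon>0$. The exponent $\frac12$ is sharp for singularities with this rate: they do not exist when $\kappa>0$ and $\beta>\frac12$, even if $\alpha+\beta<1$. The proof builds a cascade of thin layers, each of which is brought to rest along its whole length before the next one grows.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns singularity formation in the 2D incompressible Boussinesq equations with fractional dissipation,
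\begin{equation}\label{BQE}
\begin{cases}
\pp_t u+u\cdot\na u+\nu\Lambda^\alpha u=-\na p+\theta\ee+f,\qquad x\in\R^2,\ t>0,\\
\na\cdot u=0,\\
\pp_t\theta+u\cdot\na\theta+\kappa\Lambda^\beta\theta=g.
\end{cases}
\end{equation}
Here $u$ is the velocity, $p$ the pressure, $\theta$ the temperature, $\ee=(0,1)$, $\Lambda=\sqrt{-\Delta}$, $\nu,\kappa\ge0$ and $\alpha,\beta\in(0,1)$. The forces $f$ and $g$ are smooth functions of time with values in $H^\infty=\bigcap_mH^m(\R^2)$. The basic question about \eqref{BQE} is how much dissipation is needed to prevent blow-up.

The line $\alpha+\beta=1$ is regarded as critical. Without forces, global regularity at its endpoints is due to Hmidi, Keraani and Rousset \cite{HKR1,HKR2}. Jiu, Miao, Wu and Zhang \cite{JMWZ} reached its interior, for $\alpha>0.9132\ldots$, by reducing \eqref{BQE} to a critical active scalar equation and applying the method of Constantin and Vicol \cite{CV}. Their range was enlarged in \cite{SW,WXXY}, and recently to $\alpha>\frac{\sqrt{57}-5}{4}$ by Li, Wu, Xu and Ye \cite{LWXY}. Subcritical results can be found in \cite{SWXY}, where the case $\alpha=\beta\ge\sqrt{13}-3$ is settled and the supercritical regime $\alpha+\beta<1$ is described as largely out of reach.

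The singularities in the literature concern $\nu=\kappa=0$. Chen and Hou \cite{CH} proved blow-up in the presence of a boundary. In the plane, C\'ordoba, La\'in-Sanclemente and Mart\'inez-Zoroa \cite{CLM} obtained blow-up with a force of limited smoothness, using the layer cascades introduced by C\'ordoba and Mart\'inez-Zoroa \cite{CM1,CM2}. Alp\"oge and Buckmaster \cite{AB} made the force smooth. For the 3D Navier--Stokes equations with weak fractional dissipation, a cascade of this kind appears in \cite{CMZh}. Our main result is the following.

\begin{thm}\label{main}
Let $\nu,\kappa\ge0$ and $0<\alpha,\beta<\frac12$. There are $T>0$ and $f,g\in C^\infty([0,T];H^\infty)$ such that \eqref{BQE} with zero initial data has a solution $(u,\theta)\in C^\infty([0,T);H^\infty)$ satisfying, for every $\varepsilon>0$,
\begin{equation}\label{blow}
\sup_{t<T}\|\theta(t)\|_{C^\varepsilon}=\infty,\qquad
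\sup_{t<T}\,(T-t)^{1+\varepsilon}\|\na u(t)\|_{L^\infty}<\infty .
\end{equation}
\end{thm}

The forces are smooth up to and including the time $T$. When $\alpha=\beta$, Theorem \ref{main} covers every supercritical exponent. It also covers the Euler--Boussinesq system $\nu=0$ with any $\beta<\frac12$. The second property in \eqref{blow} says that the velocity gradient grows at most barely faster than the self-similar rate $(T-t)^{-1}$. For such singularities the number $\frac12$ in the condition on $\beta$ cannot be increased.

\begin{thm}\label{rate}
Let $\nu\ge0$, $\kappa>0$, $0<\alpha<1$, $\frac12<\beta<1$ and $f,g\in C^\infty([0,T];H^\infty)$. Let $(u,\theta)\in C^\infty([0,T);H^\infty)$ be a solution of \eqref{BQE} that does not extend smoothly to $t=T$, and let $\om=\pp_1u_2-\pp_2u_1$. Then
$$
\limsup_{t\to T}\,(T-t)^\gamma\|\om(t)\|_{L^\infty}=\infty\qquad\text{for every }\gamma<\frac{\beta}{1-\beta}.
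$$
In particular, no solution satisfies \eqref{blow}.
\end{thm}

In the regime $\alpha\le\beta$, where thermal diffusion dominates, the threshold for singularities of the type \eqref{blow} is therefore $\beta=\frac12$. For $\alpha<\frac12$ it lies strictly below the critical line. We do not prove blow-up without forces, and we do not treat $\alpha\ge\frac12$. Nor do we decide the case $\beta=\frac12$, or whether faster singularities exist for $\frac12<\beta\le1-\alpha$.

We now explain the proof of Theorem \ref{main}. A fluid at rest with an unstable vertical temperature gradient of size $A$ amplifies perturbations at the rate $\sqrt A$. As in \cite{CLM,AB}, we let a minute seed grow into a layer with a larger gradient, bring that layer to rest in a horizontal position, and repeat. Dissipation at the length scale $L$ is negligible if $L^{-\alpha}+L^{-\beta}\ll\sqrt A$. To approach the exponent $\frac12$ we thus need $A=L^{-1+o(1)}$. In other words, almost no temperature contrast may be lost along the cascade.

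This requirement causes the main difficulty. Normalize $A=1$. A layer that produces a gradient $\rho\gg1$ carries a shear of size $\rho$, while the next layer grows only at the rate $\sqrt\rho$. The shear must therefore be removed to a relative accuracy better than $\rho^{-1/2}$, and in the whole plane, since the pressure is nonlocal. But when little contrast is lost, the nonlinear effects in the layer have relative size $\rho^{-o(1)}$. It is then not enough to stop the linear part of the layer, or to stop the layer at one point.

We use a single thin layer around a material curve. Its particles move, up to an error of the order of the thickness, like beads on a moving wire. They all lie on one invariant surface of a three-dimensional ODE, and this surface depends only on the motion of the curve. We steer the curve by finitely many auxiliary layers so that, at the final time, the momentum on this surface vanishes to any prescribed order. The nondegeneracy needed for this reduces to a Cauchy determinant. The remaining errors are removed with a right inverse of the linearized operator. It loses only powers of a logarithm, although the background is exponentially unstable.

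The paper is organized as follows. Section \ref{sec:rate} proves Theorem \ref{rate}. Section \ref{sec:lin} introduces the function classes and the right inverse. Section \ref{sec:aff} studies layers in affine flows. Section \ref{sec:steer} steers the curve, and Section \ref{sec:thin} constructs the thin layer. The last section proves Theorem \ref{main}.

\section{A lower bound on the blow-up rate}\label{sec:rate}

This section proves Theorem \ref{rate}. We use the inhomogeneous Littlewood--Paley operators $\Delta_j,S_j$ and Besov spaces of \cite{BCD}.

\begin{proof}[Proof of Theorem \ref{rate}]
The norms $\|u\|_{L^2}$ and $\|\theta\|_{L^2\cap L^\infty}$ are bounded on $[0,T)$. Fix a small $\eta>0$ and set $p=2/\eta$, $s=1+2\eta$,
$$
\Omega(t)=1+\sup_{t'\le t}\|\om(t')\|_{L^\infty},\qquad X(t)=1+\sup_{t'\le t}\|\theta(t')\|_{B^s_{p,\infty}}.
$$
We have $\|\na\Delta_ju\|_{L^\infty}\le C\Omega$ for $j\ge-1$. Bony's decomposition gives $\Delta_j(u\cdot\na\theta)=S_ju\cdot\na\Delta_j\theta+R_j$ for $j\ge0$, with
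$$
\|R_j\|_{L^p}\le C(j+2)\,\Omega\sum_k2^{-|j-k|}\|\Delta_k\theta\|_{L^p}\le C\,\Omega\,2^{-(s-\beta)j}\|\theta\|_{B^{s-\beta+\eta}_{p,\infty}},
$$
because $0<s-\beta+\eta<1$. The generalized Bernstein inequality of \cite{CMZ} states that $\int|\Delta_j\theta|^{p-2}\Delta_j\theta\,\Lambda^\beta\Delta_j\theta\,dx\ge c\,2^{\beta j}\|\Delta_j\theta\|_{L^p}^p$ for $j\ge0$. Hence
$$
\frac d{dt}\|\Delta_j\theta\|_{L^p}+c\kappa2^{\beta j}\|\Delta_j\theta\|_{L^p}\le\|R_j\|_{L^p}+\|\Delta_jg\|_{L^p}.
$$
Integration and interpolation yield $X\le C+C\Omega X^{1-(\beta-\eta)/s}$. Since $s-\frac2p>1$,
$$
\|\na\theta\|_{L^\infty}\le CX\le C\Omega^\mu,\qquad\mu=\frac{1+2\eta}{\beta-\eta}.
$$
If $\Omega$ were bounded, then $\om$ and $\na\theta$ would be bounded. The usual energy estimates with the logarithmic Sobolev inequality would then bound every $H^m$ norm up to time $T$. So $\Omega(t)\to\infty$. The maximum principle for the vorticity equation gives $\Omega(t')\le\Omega(t)+C\int_t^{t'}\Omega^\mu$ for $t<t'<T$. It follows that $\Omega(t)\ge c(T-t)^{-1/(\mu-1)}$. Finally, $\frac1{\mu-1}\to\frac\beta{1-\beta}$ as $\eta\to0$.
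\end{proof}

\section{Function classes and the linearized equations}\label{sec:lin}

This section sets up one step of the cascade and shows how to correct approximate solutions.

A \emph{state} is a smooth pair $W=(U,\Theta)$ that is odd in $x$ and satisfies $\na\cdot U=0$. With $\PP$ the Leray projector, its residual is
$$
\cR(W)=\big(\PP(\pp_tU+U\cdot\na U+\nu\Lambda^\alpha U-\Theta\ee),\ \pp_t\Theta+U\cdot\na\Theta+\kappa\Lambda^\beta\Theta\big).
$$
The rescaling
$$
\cZ_{L,A}W(x,t)=\big(L^{-1}A^{-1/2}U,\ L^{-1}A^{-1}\Theta\big)(Lx,A^{-1/2}t)
$$
preserves the form of the equations and replaces $(\nu,\kappa)$ by $A^{-1/2}(\nu L^{-\alpha},\kappa L^{-\beta})$.

\begin{define}
Let $0<\delta<\frac1{10}$. A state $W\in C^\infty(\R;H^\infty)$ is \emph{$(\delta,D)$-quiet} if
\begin{enumerate}
\item its spatial Fourier transform is supported in $|\xi|\le\delta$, and $\|\pp_t^jW\|_{L^\infty(\R^3)}\le D^{\max(j,1)}$ for all $j\ge0$;
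\item $\pp_2\Theta(0,0)=-1$ and, for $|t|\le(\log\delta)^2$, we have $\|\na\Theta\|_{L^\infty}\le2$ and
$$
\|\na U\|_{L^\infty}+\|\pp_1\Theta\|_{L^\infty}+\|(\pp_t+U\cdot\na)\na\Theta\|_{L^\infty}\le\delta .
$$
\end{enumerate}
\end{define}

A quiet state remains quiet if $\delta$ or $D$ is increased. In the description of one step, $N\ge20$ is a fixed integer, $\delta$ is sufficiently small in terms of $N$, and
$$
\lambda=\delta^{-N},\qquad r=\delta^{-1/200},\qquad\tau=(\log\delta)^2,\qquad I=[-\tau,1].
$$
A number $\sigma>0$, depending only on $N$, will be fixed in Section \ref{sec:aff}. Constants $C$ may depend on $\alpha,\beta,N$, on the order of derivatives involved and on an accuracy $J$. They never depend on $\delta$ or on the quiet state. We write
$$
X\lesssim Y\quad\text{for}\quad|X|\le C\tau^CY .
$$
Except in Section \ref{sec:aff}, the symbol $O(\cdot)$ has the same meaning. Any positive power of $\delta$ absorbs $\tau^C$, and $e^{-\sigma\tau}\lesssim\delta^J$ for every $J$.

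Let $(s,n)$ be fixed linear coordinates on $\R^2$. For $\xi\in\mathbb Z^2$ let $\Box_\xi$ be the Fourier projection onto $\xi+[0,1)^2$ in the dual variables, and put
$$
[f]_\xi=\sup_{t\in I}e^{-\sigma t}\|\Box_\xi f(t)\|_{L^2}.
$$
Let $\chi_1=\arctan n$. Let $\chi_2(s)$ be smooth, equal to $0$ for $|s|\le2$ and to $1$ for $|s|\ge3$.

\begin{define}
A function $f$, which depends on $\delta$, belongs to the smooth class $\cS$, the thin class $\cT$ or the outer class $\cO$ if, for every $m$,
\begin{align*}
\cS:&\quad[f]_\xi\lesssim\langle\xi\rangle^{-m},\\
\cT:&\quad[f]_\xi\lesssim\lambda^{-1}\langle\xi_1\rangle^{-m}\langle\xi_2/\lambda\rangle^{-m},\\
\cO:&\quad[f]_\xi\lesssim\lambda^{-1}\langle\xi_2\rangle^{-1}\langle\xi_1\rangle^{-m}\langle\xi_2/\lambda\rangle^{-m}.
\end{align*}
It belongs to $\cT_0$ if $f\in\cT$ and $\chi_1f,\chi_2f\in\cO$.
\end{define}

Thus $f\in\cS$ means $\|f(t)\|_{H^m}\lesssim e^{\sigma t}$ for all $m$. Summation in $\xi$ shows that $|f|\lesssim e^{\sigma t}$ for $f\in\cT$, and $|f|\lesssim\lambda^{-1}$ for $f\in\cO$. The derivative $\pp_s$ preserves $\cT$ and $\cO$. Moreover
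\begin{equation}\label{rules}
\begin{gathered}
\lambda^{-1}\cT\subset\cO\subset\cT,\qquad\pp_n\cT\subset\lambda\cT,\qquad\pp_n\cO\subset\cT,\\
\cT\cdot\cT\subset\cT,\qquad\cO\cdot\cT\subset\lambda^{-1}\cT .
\end{gathered}
\end{equation}
The product rules follow from $\|\Box_\xi f\,\Box_{\xi'}g\|_{L^2}\le C\|\Box_\xi f\|_{L^2}\|\Box_{\xi'}g\|_{L^2}$ by convolving the weights.

We call an operator $T$ \emph{regular} if $T$ and each of its iterated commutators with $\pp_s,\pp_n$ have norm $\lesssim1$ on $L^2$. In that case $\|\Box_\xi T\Box_{\xi'}\|\lesssim\langle\xi-\xi'\rangle^{-m}$ for all $m$. Hence a family $T(t)$ that is regular uniformly in $t$ preserves $\cS$, $\cT$ and $\cO$. Products of regular operators are regular, and so are inverses of norm $\lesssim1$. The basic examples are $\PP$ and multiplication by a function that is $\lesssim1$ together with each of its derivatives.

\begin{lemma}\label{calc}
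The commutator $[\chi_i,\PP]$ maps $\cT$ into $\cO$, so $\PP$ preserves $\cT_0$. If $z\in\cT$ is a divergence-free field with components $(z^s,z^n)$, then $z^n\in\cO$. If $\na\pi\in\cT$, then $\pp_s\pi\in\cO$. If $z,f\in\cT_0$ and $\na\cdot z=0$, then $z\cdot\na f\in\cT_0$.
\end{lemma}

\begin{proof}
If $\chi$ is bounded with all its derivatives, then $[\chi,\PP]$ maps $L^2$ into $H^1$. This is trivial for the low frequency part of $\PP$, and the rest of $\PP$ is a pseudodifferential operator of order zero. Applying this to the derivatives of $\chi_i$ shows that $\langle\na\rangle[\chi_i,\PP]$ is regular, which proves the first claim. The next two follow from $\pp_nz^n=-\pp_sz^s$ and $\pp_n(\pp_s\pi)=\pp_s(\pp_n\pi)$. Finally, \eqref{rules} gives $z^s\pp_sf+z^n\pp_nf\in\cT$ and
\[
\chi_i\,z\cdot\na f=(\chi_iz^s)\pp_sf+z^n\pp_n(\chi_if)-z^nf\,\pp_n\chi_i\in\cO\cdot\cT\subset\cO.\qedhere
\]
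\end{proof}

Let $V=(U,\Theta)$ be a state on $I$. Let $\Phi(a,t)$ be the flow of $U$ with $\Phi(a,-\tau)=a$, and let $F=\na_a\Phi$. We call $V$ \emph{admissible} if $\na^mV\lesssim1$ for all $m\ge1$ and
\begin{equation}\label{adm}
\|\na U(t)\|_{L^\infty}+\|(\na\Theta)\circ\Phi(t)+b\,\ee\|_{L^\infty}\le C(\delta^{1/2}+e^{\sigma t})
\end{equation}
for some time-independent function $b(a)$ with $|b|\le2$. Then $|F|+|F^{-1}|\le C$, and $\na^mF,\na^m\dot F\lesssim1$. A dot denotes $\pp_t$.

We describe a perturbation $w=(v,\vt)$ of $V$ by $Z=(z,\vt\circ\Phi)$, where $z=F^{-1}v\circ\Phi$ is divergence free. We keep writing $\vt$ for $\vt\circ\Phi$. Composition with $\Phi$ followed by multiplication by $F^t$ takes gradients to gradients. So $\cR(V+w)-\cR(V)$ corresponds, modulo a gradient in the first component, to
\begin{equation}\label{pulled}
\begin{aligned}
\cR_1(Z)&=F^t\big((\pp_t+z\cdot\na)(Fz)+\dot Fz+\nu\Lambda_\Phi^\alpha(Fz)-\vt\ee\big),\\
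\cR_2(Z)&=(\pp_t+z\cdot\na)\vt+z\cdot\na(\Theta\circ\Phi)+\kappa\Lambda_\Phi^\beta\vt ,
\end{aligned}
\end{equation}
where
$$
\Lambda_\Phi^\alpha f(a)=c_\alpha\int\frac{f(a)-f(a+a')}{|\Phi(a+a')-\Phi(a)|^{2+\alpha}}\,da'.
$$
Each $a$-derivative of this kernel is $\lesssim|a'|^{-2-\alpha}$, and $\|f-f(\cdot+a')\|_{L^2}\le\min(|a'|,2)\|f\|_{H^1}$. Hence $\Lambda_\Phi^\alpha\langle\na\rangle^{-1}$ is regular. By \eqref{rules},
\begin{equation}\label{diss}
\Lambda_\Phi^\alpha\cS\subset\cS,\qquad\Lambda_\Phi^\alpha\cT\subset\lambda\cT\subset\lambda^2\cT_0 .
\end{equation}
The operator $K=\PP F^tF\PP+1-\PP$ is regular and uniformly positive. Set
$$
\cE(Z)=\big(K^{-1}\PP\cR_1(Z),\ \cR_2(Z)\big).
$$
Its $L^2$ norm is comparable to that of $\cR(V+w)-\cR(V)$. Apart from the quadratic and the dissipative terms, $\cE(Z)$ equals $\dot Z+BZ$, where
$$
B(z,\vt)=\big(K^{-1}\PP F^t(2\dot F\PP z-\vt\ee),\ \PP z\cdot\na(\Theta\circ\Phi)\big).
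$$
This formula defines a regular operator $B(t)$ on $L^2(\R^2;\R^3)$. By Lemma \ref{calc}, the commutators of $\chi_i$ with $K^{-1}$, $B$ and $B^*$ map $\cT$ into $\cO$.

\begin{prop}\label{inverse}
Let $V$ be admissible. Then $\pp_t+B$ has a right inverse $S$ on $I$ that preserves $\cS$ and $\cT_0$, as well as oddness and the divergence-free condition. It depends continuously on $B$.
\end{prop}

\begin{proof}
\emph{Step 1: a right inverse of norm $\lesssim1$ on $e^{\sigma t}L^2(I\times\R^2)$.} Let $\Pi\vt=\PP(\vt\ee)$ and $B_0(z,\vt)=-(\Pi\vt,b\,\Pi^*z)$. Let $\mathcal I$ denote integration in time from $-\tau$, which is bounded on the weighted space. The equation $(\pp_t+B_0)Z=(f_1,f_2)$ is solved by
$$
z=\dot y+\mathcal If_1,\qquad\vt=b\,\Pi^*y+f_3,\qquad f_3=\mathcal I(f_2+b\,\Pi^*\mathcal If_1),
$$
provided $\ddot y-\Pi b\Pi^*y=\Pi f_3$. The operator $\Pi b\Pi^*$ is bounded and self-adjoint. For its spectral value $\varsigma$ we use the Green function
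$$
1_{t'<t}\frac{\sinh(\sqrt\varsigma(t-t'))}{\sqrt\varsigma}\quad\text{if }\varsigma\le\sigma^2,\qquad
-\frac{e^{-\sqrt\varsigma|t-t'|}}{2\sqrt\varsigma}\quad\text{if }\varsigma>\sigma^2 .
$$
These kernels and their $t$-derivatives are bounded by $C\tau e^{\sigma(t-t')}$. So $\pp_t+B_0$ has a right inverse of norm at most $C\tau^2$.

By \eqref{adm}, $\|B(t)-B_0\|\le C(\delta^{1/2}\tau+e^{\sigma t})$. Let $\tau'$ be a large multiple of $\log\tau$. A Neumann series then gives a right inverse of $\pp_t+B$ on $[-\tau,-\tau']$. We continue the solution to $[-\tau',1]$ as an initial value problem, at the cost of a factor $e^{C\tau'}\lesssim1$.

\emph{Step 2: the solution of least norm.} We conjugate by the weight and consider $M=\pp_t+\sigma+B$ on $L^2(I\times\R^2)$. Step 1 and duality give $\|y\|_{L^2}\lesssim\|M^*y\|_{L^2}$ for $y\in H^1_0(I;L^2)$, and hence $\|y\|_{H^1_tL^2}\lesssim\|M^*y\|_{L^2}$. Therefore $MM^*:H_0^1(I;L^2)\to H^{-1}(I;L^2)$ has an inverse $\mathcal G$ of norm $\lesssim1$. Set $S=M^*\mathcal G$. Then $MS=1$, and $S$ is continuous in $B$. It commutes with the reflection $a\mapsto-a$ and with $(z,\vt)\mapsto(\PP z,\vt)$, because $B$ and $B^*$ do.

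Conjugation by a translation in $a$ changes $B$ smoothly in operator norm, with derivatives $\lesssim1$. Hence $\mathcal G$, $S$ and $M^*\mathcal GM$ are regular on $L^2(I\times\R^2)$. They preserve the versions of $\cS,\cT,\cO$ defined with the $L^2$ norm in time. The identity
$$
[\chi_i,S]=(1-M^*\mathcal GM)[\chi_i,B^*]\mathcal G-S[\chi_i,B]S
$$
shows that $S$ also preserves that version of $\cT_0$. To recover the supremum in time for $Z=Sf$, we use the equations $MZ=f$ and $M(\chi_iZ)=\chi_if-[\chi_i,B]Z$ to bound the time derivatives.
\end{proof}

\begin{lemma}\label{correct}
Let $V$ be admissible, $0\le\nu,\kappa\le\lambda^{-3}$, $\cX\in\{\cS,\cT_0\}$ and $\epsilon\le r^{-1}$. Let $Z_0\in r^{-1}\cX$ and $f$ be odd, with divergence-free first components, and suppose that $\cE(Z_0)+f\in\epsilon\cX$. Then for every $J$ there is $Z\in Z_0+\epsilon\cX$, odd and with divergence-free first component, such that $\cE(Z)+f\in\delta^J\cX$.
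\end{lemma}

\begin{proof}
Set $Z_{i+1}=Z_i-S(\cE(Z_i)+f)$. Then $\cE(Z_{i+1})+f$ is the difference between the quadratic and dissipative terms at $Z_{i+1}$ and at $Z_i$. By Lemma \ref{calc} and \eqref{diss}, we obtain inductively $\cE(Z_i)+f\in\epsilon r^{-i}\cX$. We stop at $i=200J$.
\end{proof}

\section{Layers in an affine flow}\label{sec:aff}

This section contains the finite-dimensional part of the construction. Nothing in it depends on $\delta$.

Let $\Phi(t)\in SL_2(\R)$ be smooth for $t\le1$, with
\begin{equation}\label{decay}
|\Phi(t)-\mathrm{Id}|+|\dot\Phi(t)|\le C_1e^{\sigma_1t},\qquad\sigma_1>0 .
\end{equation}
It is the flow of the affine state $V_\Phi=(\dot\Phi\Phi^{-1}x,\,-(\Phi^{-1}x)_2)$. Given a direction $d=(d_1,d_2)$, we use the coordinates
\begin{equation}\label{sn}
s=\frac{d\cdot a}{|d|^2},\qquad n=d_1a_2-d_2a_1,
\end{equation}
so that $\pp_s=d\cdot\na_a$. Let $y(t)$ solve
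\begin{equation}\label{amp}
\frac d{dt}\big(|\Phi d|^2\dot y\big)=d_2\,(\Phi d)_2\,y .
\end{equation}
The \emph{layer} in $V_\Phi$ with direction $d$, amplitude $y$ and even stream function $\psi(s,n)$ is the perturbation given by
\begin{equation}\label{layer}
z^s=\dot y\,\pp_n\psi,\qquad z^n=-\dot y\,\pp_s\psi,\qquad\vt=d_2\,y\,\pp_n\psi .
\end{equation}
It is a localized plane wave of the type studied by Craik and Criminale \cite{CC}.

We insert \eqref{layer} into \eqref{pulled}, with $F=\Phi$ and $\Theta\circ\Phi=-a_2$. Among the linear nondissipative terms, those containing $\pp_n\psi$ cancel in $\cR_2$. In $\cR_1$ they are orthogonal to $d$ by \eqref{amp}. They therefore have the form $c(t)\pp_n\psi\,\na n=\na(c\psi)-c\,\pp_s\psi\,\na s$. Thus, modulo a gradient,
\begin{equation}\label{linerr}
\text{the linear nondissipative part of \eqref{pulled} equals }\ \mathbf c(t)\,\pp_s\psi,
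\end{equation}
where $|\mathbf c|\le C(|y|+|\dot y|)$. If $\pp_n\psi=n$ near the origin, then adding the layer turns $V_\Phi$ there into $V_{\Phi_+}$, with $\Phi_+a=\Phi(a+y\,n(a)\,d)$.

\begin{lemma}\label{ric}
Assume \eqref{decay}, and let $d=(1,k)$ with $k\ne0$ small in terms of $C_1,\sigma_1$. Then \eqref{amp} has a solution $y_k$ with $y_k(0)=1$ such that, uniformly for $t\le1$,
\begin{gather*}
y_k(t)=e^{|k|t/\sqrt{1+k^2}}\,(1+O(k)),\\
m_k(t):=\frac{|\Phi d|^2\dot y_k}{k\,y_k}=\operatorname{sgn}k+\int_{-\infty}^t\Phi_{21}\,dt'+O(k).
\end{gather*}
The constants depend only on $C_1,\sigma_1$, and $m_k$ depends continuously on $\Phi$.
\end{lemma}

\begin{proof}
Equation \eqref{amp} becomes $\dot m=(\Phi d)_2-km^2/|\Phi d|^2$. Writing $m=\sqrt{1+k^2}\operatorname{sgn}k+\widetilde m$, we get
$$
\frac{d\widetilde m}{dt}=\Phi_{21}+O\big(|k|(e^{\sigma_1t}+|\widetilde m|+\widetilde m^2)\big).
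$$
For small $k$ the integrated equation is a contraction on a ball of $e^{\sigma_1t}L^\infty$. We then set $y_k=\exp\big(k\int_0^tm/|\Phi d|^2\big)$.
\end{proof}

We next construct an affine flow in which a layer is horizontal and at rest at $t=0$. Let $q_0>0$ be small, $|c_1|\le q_0$ and $\frac12\le c_2\le2$. A layer in $V_{\mathrm{Id}}$ with direction $(0,1)$ and amplitude $-c_1e^t$ produces the flow
$$
\Phi_1a=(a_1,\ a_2+c_1e^ta_1).
$$
A layer in $V_{\Phi_1}$ with direction $(1,-q_0)$ and amplitude $Y/q_0$, where $Y=c_2y_{-q_0}$, then produces
$$
\Phi_0a=\Phi_1\big(a+Y(a_1+a_2/q_0)(1,-q_0)\big).
$$
We have $(\Phi_0)_{21}=-q_0Y+c_1e^t(1+Y)$, so $\int_{-\infty}^0(\Phi_0)_{21}\,dt=-c_2+O(q_0)$. Fix $q_0$ so small that this error is at most $\frac14$. The flow $\Phi_0$ satisfies \eqref{decay} with $\sigma_1=q_0/2$, uniformly in $c_1,c_2$. From now on $y_k$ and $m_k$ refer to $\Phi_0$.

Let $0<q\ll q_0$ and $e^0(t)=\Phi_0(t)(1,q)$. With $c'=c_2(1+q/q_0)$ we have
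$$
e^0(0)=\big(1+c',\ q-q_0c'+c_1(1+c')\big).
$$
We take $c_1=(q_0c'-q)/(1+c')$. By Lemma \ref{ric}, $|m_q(0)-1+c_2|\le\frac14+O(q)$. The intermediate value theorem gives $c_2$ such that
\begin{equation}\label{rest}
e_2^0(0)=0,\qquad e_1^0(0)>0,\qquad m_q(0)=0 .
\end{equation}

Condition \eqref{rest} stops the linear part of a layer with direction $(1,q)$. To stop its nonlinear part, consider a moving curve $\Gamma(s,t)$, odd in $s$, in an odd temperature field $\Theta$. Put
\begin{equation}\label{EhQ}
E=|\pp_s\Gamma|^2,\qquad h=\pp_s\Gamma_2,\qquad Q=-\pp_s(\Theta\circ\Gamma).
\end{equation}
We shall see in Section \ref{sec:thin} that the position $s$, momentum $\mu$ and excess temperature $\vt$ of a particle in a thin layer around $\Gamma$ nearly satisfy
\begin{equation}\label{bead}
\dot s=\frac\mu E,\qquad\dot\mu=\frac{E_s\mu^2}{2E^2}+h\vt,\qquad\dot\vt=\frac{Q\mu}E .
\end{equation}
The graph $\mu=H(s,\vt,t)$ is invariant under \eqref{bead} if
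\begin{equation}\label{HJ}
H_t+\frac HE(H_s+QH_\vt)-\frac{E_sH^2}{2E^2}=h\vt .
\end{equation}
Let $\cP$ be the space of odd polynomials in $(s,\vt)$ that are divisible by $\vt$ and have degree at most $N$. Expanding at the origin and discarding terms of degree above $N$, we regard \eqref{HJ} as an ODE in $\cP$. For $\Gamma=se^0(t)$ and $Q=q$ it has the solution $H=m_q(t)\vt$, which vanishes at $t=0$.

We vary this curve in a direction $\Gamma'$, keeping $Q=q$. Primes denote first variations, so $E'=2e^0\cdot\pp_s\Gamma'$ and $h'=\pp_s\Gamma_2'$. With $E=|e^0|^2$, $m=m_q$ and $y=y_q$, the linearized equation is
\begin{equation}\label{linHJ}
H_t'+\frac{m\vt}E(H_s'+qH_\vt')+\frac{qm}EH'=\vt\Big(h'+\frac{qm^2E'}{E^2}+\frac{m^2\vt E_s'}{2E^2}\Big).
\end{equation}
Since $qm/E=\dot y/y$, its characteristics are $s=s_0+s_1y(t)$, $\vt=qs_1y(t)$, and $y$ is an integrating factor. In particular its forward propagator on $\cP$ is bounded. The solution that vanishes at $t=-\infty$ satisfies
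\begin{equation}\label{Mel}
H'(s_0+s_1,qs_1,0)=qs_1\int_{-\infty}^0y^2\Big(h'+\frac{qm^2E'}{E^2}+\frac{qm^2s_1yE_s'}{2E^2}\Big)dt,
\end{equation}
where the integrand is evaluated at $s=s_0+s_1y(t)$. We use the variations
\begin{equation}\label{var}
\Gamma_{jl}'(s,t)=\frac{s^j}{2l}\,\Phi_0(t)\big(y_{lq}(t)\,(1,lq)-y_{-lq}(t)\,(1,-lq)\big).
\end{equation}
Here $j\le N$ is odd and $2\le l\le j+1$, and we add the pair $(j,l)=(1,3)$. There are $1+\dim\cP$ pairs.

\begin{lemma}\label{cauchy}
If $q$ is small in terms of $N$, then the linear map $\mathcal L$ that sends $\zeta=(\zeta_{jl})$ to the pair $(h'(0,0),H'(\cdot,\cdot,0))\in\R\times\cP$ associated with $\Gamma'=\sum\zeta_{jl}\Gamma_{jl}'$ is invertible.
\end{lemma}

\begin{proof}
By Lemma \ref{ric},
$$
\Gamma_{jl}'=s^je^{lqt/\sqrt{1+l^2q^2}}\,\Phi_0(t)\big(O(q),\ q+O(q^2)\big).
$$
Apart from the common factor $js^{j-1}e^{lqt/\sqrt{1+l^2q^2}}$, we thus have $E'=O(q)$ and $h'=q+O(q^2)+O(qe^{q_0t/2})$. We take $qt$ as the variable of integration in \eqref{Mel} and let $q\to0$. Then $q^{-1}H'(s_0+s_1,qs_1,0)$ tends to
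$$
js_1\int_{-\infty}^0e^{(2+l)t}(s_0+s_1e^t)^{j-1}dt=j\sum_{i=0}^{j-1}\binom{j-1}i\frac{s_0^{j-1-i}s_1^{i+1}}{2+l+i}.
$$
Different values of $j$ give different degrees, so $\mathcal L$ is block diagonal. For $j\ge3$ the limiting block is, up to nonzero factors, the Cauchy matrix $\big(\frac1{2+l+i}\big)$, which is invertible.

For $j=1$ we have $\Gamma_{1l}'(s,0)=s\,\Phi_0(0)(0,q)$. By \eqref{rest} and $\det\Phi_0=1$, this gives $q^{-1}h'(0,0)=1/e_1^0(0)$ for both $l=2$ and $l=3$. The rows of the limiting block are therefore proportional to $(1,1)$ and $(\frac14,\frac15)$, which are independent.
\end{proof}

We fix such a $q$ and set $\sigma=q/4$. All the amplitudes above are $O(e^{\sigma t})$, together with their derivatives.

\section{Steering a material curve}\label{sec:steer}

This section realizes the motion just described inside a quiet state. For an admissible state $V$ with flow $\Phi$, let $\Gamma(s,t)=\Phi(s(1,q),t)$ and define $E,h,Q$ by \eqref{EhQ}. Let $H(t)\in\cP$ be the solution of \eqref{HJ} with $H(-\tau)=m_q(-\tau)\vt$.

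\begin{prop}\label{steer}
Let $W$ be $(\delta,D)$-quiet, $0\le\nu,\kappa\le\delta^{4N}$ and $J\ge1$. There is an admissible state $V=(U,\Theta)$ on $I$ with the following properties.
\begin{enumerate}
\item $V-W\in r^{58}\cS$ and $\|\cR(V)-\cR(W)\|_{L^2}\lesssim\delta^J$.
\item For $|a|\le1$, the functions $F-\Phi_0$, $\dot F-\dot\Phi_0$ and $\na(\Theta\circ\Phi)+\ee$ are $\lesssim r^{-1}$, together with their spatial derivatives.
\item $H$ exists on $I$, and $H-m_q\vt\lesssim r^{-1}$ in $\cP$. Moreover
\begin{equation}\label{tuned}
h(0,0)=0,\qquad H(\cdot,\cdot,0)=0 .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the layers.} Fix an even cutoff $0\le\chi_0\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. A layer of type $(j,R_1,R_2)$ is one with stream function
$$
\psi=R_1^2\,\varphi_j(n/R_1)\,\chi_0(s/R_2),\qquad\varphi_j(n)=\frac{n^{j+1}}{j+1}\chi_0(n).
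$$
Let $1\le R_1\le R_2$ and let the amplitude be $O(e^{\sigma t})$. The layer is then bounded by $CR_1e^{\sigma t}$, and its spatial derivatives by $Ce^{\sigma t}$. The term \eqref{linerr} and the quadratic terms are bounded, with their derivatives, by $CR_1^2R_2^{-1}e^{\sigma t}$, and they are supported in a set of area $CR_1R_2$. The nondissipative error of the layer thus lies in
\begin{equation}\label{layererr}
R_1^{5/2}R_2^{-1/2}\cS .
\end{equation}
For $|\zeta|\le1$ let $G_\zeta$ be the sum of the following layers:
\begin{itemize}
\item the layer in $V_{\mathrm{Id}}$ that produces $\Phi_1$, of type $(1,r^{14},r^{73})$;
\item the layer in $V_{\Phi_1}$ that produces $\Phi_0$, of type $(1,r^2,r^{13})$;
\item for each $(j,l)$ and each sign, the layer in $V_{\Phi_0}$ of type $(j,1,r)$ with direction $(1,\pm lq)$ and amplitude
$$
\pm\frac{\zeta_{jl}}r\,\frac{y_{\pm lq}}{2l\,((1\mp l)q)^j}.
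$$
\end{itemize}
Each group is supported in the region where the preceding groups are exactly affine. By \eqref{layererr}, each layer has error in $r^{-3/2}\cS$. The products of two layers of the last group lie in $r^{-2}r^{1/2}\cS$.

\emph{Step 2: correction.} Write $W=(U_W,\Theta_W)$. Bernstein's inequality gives $|\na^mW|\le C\delta$ for $m\ge2$. Since $U_W(0,t)=0$, quietness gives
\begin{equation}\label{near}
|U_W|\le\delta|x|,\qquad|\na(W-V_{\mathrm{Id}})|\le C\delta(\tau+|x|)\qquad(t\in I).
\end{equation}
The terms coupling $G_\zeta$ to $W-V_{\mathrm{Id}}$ therefore lie in $\delta r^{131}\cS$. The dissipative terms lie in $\delta^{4N}r^{58}\cS$. As $\delta=r^{-200}$, we conclude that
$$
\cR(W+G_\zeta)-\cR(W)\in r^{-3/2}\cS .
$$
Along the flow of $W+G_\zeta$, the gradient $\na\Theta_W$ changes at a rate at most $C\delta r^{14}$. Hence $W+G_\zeta$ is admissible, with $b=-\pp_2\Theta_W(\cdot,-\tau)$. We apply Lemma \ref{correct} to this state, with $\cX=\cS$, $Z_0=0$, and $f$ the above error transformed in the same way as $\cE$. We obtain
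$$
V_\zeta\in W+G_\zeta+r^{-3/2}\cS
$$
satisfying (1). It is admissible for the same reason as $W+G_\zeta$. It is continuous in $\zeta$, since it is obtained in finitely many steps.

\emph{Step 3: the choice of $\zeta$.} By \eqref{near}, on bounded sets $V_\zeta$ equals $V_{\Phi_0}$ plus the last group of layers, up to $O(r^{-3/2})$ in every $C^m$. Integration of the flow gives (2).

To first order, a layer of the last group with direction $d$ and amplitude $y$ displaces the particle $a$ by $y\,n(a)^j\Phi_0d$. By \eqref{layer} it leaves the temperature of that particle unchanged. For $a=s(1,q)$ and $d=(1,\pm lq)$ we have $n(a)=(1\mp l)qs$. Hence, near $s=0$ and with all $s$-derivatives,
$$
\Gamma=se^0+r^{-1}\sum\zeta_{jl}\Gamma_{jl}'+O(r^{-3/2}),\qquad Q=q+O(r^{-3/2}).
$$
The propagator of \eqref{linHJ} is bounded and $|I|\lesssim1$. Duhamel's formula and a continuity argument show that $H$ exists on $I$ and that $H-m_q\vt\lesssim r^{-1}$. The terms neglected in \eqref{linHJ} are $\lesssim r^{-3/2}$. By \eqref{rest},
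$$
r\,\big(h(0,0),H(\cdot,\cdot,0)\big)=\mathcal L\zeta+O(r^{-1/2}).
$$
Lemma \ref{cauchy} and Brouwer's fixed point theorem give $\zeta$ for which the left side vanishes. We take $V=V_\zeta$.
\end{proof}

\section{The thin layer}\label{sec:thin}

This section adds a thin layer around $\Gamma$ and shows that all of it is at rest at $t=0$. Set
$$
\ell=\delta^4,\qquad\bar\rho=q\,e_1^0(0)\,\delta\lambda,\qquad t_*=8\tau\bar\rho^{-1/2}.
$$
Since $N\ge20$, we have $t_*\le\ell$ and $\ell\bar\rho^{1/2}\ge1$.

\begin{prop}\label{thin}
Let $V$ be given by Proposition \ref{steer}, with $J\ge N$. There is a state $w=(v,\vt)$ on $I$ such that
\begin{equation}\label{thin1}
\begin{gathered}
\|\cR(V+w)-\cR(V)\|_{L^2}\lesssim\delta^J,\qquad|w|\lesssim\delta,\qquad|\na w|\lesssim\bar\rho,\\
\|\na^mw\|_{L^2}\lesssim e^{\sigma t}(\lambda/\ell)^m\quad(m\ge0).
\end{gathered}
\end{equation}
For $|t|\le t_*$ it satisfies
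\begin{gather}
\|\na v\|_{L^\infty}\lesssim\delta^{7/2}\bar\rho^{1/2},\qquad\|\pp_1\vt\|_{L^\infty}\lesssim\delta^4\bar\rho,\label{thin2}\\
\pp_2\vt(0,t)=-\bar\rho\,(1+O(r^{-1})),\qquad\|\na\vt\|_{L^\infty}\le\bar\rho\,(1+O(r^{-1})).\label{thin3}
\end{gather}
\end{prop}

\begin{proof}
We replace $V$ by $\cZ_{\ell,1}V$ and $H$ by $\ell^{-1}H(\ell s,\ell\vt,t)$. This does not change the supremum of any gradient. It preserves admissibility and properties (2) and (3) of Proposition \ref{steer}. The new dissipation coefficients are at most $\lambda^{-3}$. In addition, $\na F\lesssim\ell$, and for $|s|\le3$, $|\vt|\le1$ equation \eqref{HJ} now holds pointwise up to an error $\lesssim\ell^N\le\lambda^{-1}$. We use the coordinates \eqref{sn} with $d=(1,q)$.

\emph{Step 1: construction.} Let $\varphi$ be the multiple of $\chi_0*\chi_0$ with $\varphi''(0)=-1$. By the Cauchy--Schwarz inequality, $|\varphi''|\le1$. Define $Z_0$ by \eqref{layer} with
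$$
y=\delta y_q,\qquad\psi=\lambda^{-1}\varphi(\lambda n)\chi_0(s).
$$
Consider a function $c(s,n,t)\phi(\lambda n)$, where $\phi\in C_0^\infty$ and $c$ is supported in $|s|\le2$ and is $\lesssim e^{\sigma t}$ with all its spatial derivatives. It lies in $\cT$. Its product with $\chi_1$ lies in $\lambda^{-1}\cT$, and its product with $\chi_2$ is zero. So it lies in $\cT_0$. In particular $Z_0\in\delta\cT_0$.

By property (2), replacing the coefficients in the linear nondissipative part of \eqref{pulled} by those of $V_{\Phi_0}$ makes an error in $\delta r^{-1}\cT_0$. The term \eqref{linerr} and the dissipative terms lie in $\delta\lambda^{-1}\cT_0$, and the quadratic terms in $\delta^2\cT_0$. Thus $\cE(Z_0)\in\delta r^{-1}\cT_0$. Lemma \ref{correct} gives
\begin{equation}\label{Zfinal}
Z=(z,\vt)\in Z_0+\delta r^{-1}\cT_0,\qquad\cE(Z)\in\delta^J\cT_0 .
\end{equation}
The corresponding perturbation $w$, in the original variables, satisfies \eqref{thin1}. From Lemma \ref{calc} and the definition of $\cT_0$ we obtain
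\begin{equation}\label{loc}
z^n\lesssim\lambda^{-1},\qquad\chi_iZ\lesssim\lambda^{-1},\qquad\chi_i\na Z\lesssim1\qquad(i=1,2).
\end{equation}

\emph{Step 2: the motion of particles.} We have $\cR_1(Z)=K\cE_1(Z)-\na\pi$ for some $\pi$, where $\cE_1$ is the first component of $\cE$. By \eqref{Zfinal}, $\dot Z\in\cT$, and hence $\cR_1(Z)\in\cT$. So $\na\pi\in\cT$, and Lemma \ref{calc} gives $\pp_s\pi\lesssim\lambda^{-1}$.

Let $D_z=\pp_t+z\cdot\na$, $e=\pp_s\Phi=Fd$ and $\mu=e\cdot Fz$. The scalar product of $\cR_1(Z)$ with $d$ gives
$$
e\cdot D_z(Fz)=-e\cdot\dot Fz+e_2\vt+O(\lambda^{-1}).
$$
By \eqref{loc}, up to errors $O(\lambda^{-1})$ we have $Fz=z^se$, $\dot Fz=z^s\dot e$ and $D_ze=\dot e+z^s\pp_se$. Therefore
\begin{equation}\label{mom}
\begin{aligned}
\mu&=|e|^2z^s+O(\lambda^{-1}),\\
D_z\mu&=\tfrac12\pp_s|e|^2\,(z^s)^2+e_2\vt+O(\lambda^{-1}),\\
D_z\vt&=-z^s\pp_s(\Theta\circ\Phi)+O(\lambda^{-1}).
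\end{aligned}
\end{equation}
We may evaluate the coefficients at $(s,0)$ instead of $(s,n)$, since this makes an error $\lesssim|\chi_1Z|\lesssim\lambda^{-1}$. So along every trajectory of $z$, the triple $(s,\mu,\vt)$ satisfies \eqref{bead} up to $O(\lambda^{-1})$.

\emph{Step 3: the layer comes to rest.} In the strip $|s|\le3$ let $\widetilde\mu=\mu-H(s,\vt,t)$. By Step 2 and \eqref{HJ},
\begin{align*}
D_z\widetilde\mu&=-\Big(\frac{H_s+QH_\vt}E-\frac{E_s(\mu+H)}{2E^2}\Big)\widetilde\mu+O(\lambda^{-1})\\
&=-\Big(\frac{\dot y_q}{y_q}+O(r^{-1})\Big)\widetilde\mu+O(\lambda^{-1}).
\end{align*}
Follow a trajectory backward until $t=-\tau$ or $|s|=3$. There $Z\lesssim\lambda^{-1}$, by the weight $e^{\sigma t}$ or by \eqref{loc}. As $H$ is divisible by $\vt$, also $\widetilde\mu\lesssim\lambda^{-1}$ there. Since $y_q(t')\le Cy_q(t)$ for $t'\le t$, we conclude that $\widetilde\mu\lesssim\lambda^{-1}$ in the whole strip. Now \eqref{tuned} and \eqref{loc} give
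$$
\|z(0)\|_{L^\infty(\R^2)}\lesssim\lambda^{-1}.
$$

\emph{Step 4: the bounds for $|t|\le t_*$.} Let $\Sigma=\{|s|\le3,\ |n|\le1\}$. Since $h(0,0)=0$ and $\na F\lesssim\ell$, we have $e_2\lesssim\ell+t_*\lesssim\ell$ on $\Sigma$. Outside $\Sigma$ we have $Z\lesssim\lambda^{-1}$ and $\na Z\lesssim1$. So \eqref{mom} gives $D_z\mu\lesssim|\mu|+\delta\ell+\lambda^{-1}$ everywhere. Integrating from $t=0$, we find
$$
\lambda\|z\|_{L^\infty}\lesssim1+\lambda\delta\ell t_*\lesssim\ell\bar\rho^{1/2}.
$$
We interpolate with $\|\na^mz\|_{L^\infty}\lesssim\lambda^m$ for $m=2N$. This gives $\|\na z\|_{L^\infty}\lesssim\lambda^{1/m}\ell\bar\rho^{1/2}$, which is the first bound in \eqref{thin2}.

For the second, we use $e_1\pp_{x_1}\vt=\pp_s\vt-e_2\pp_{x_2}\vt$ on $\Sigma$. There $|e_1|\ge C^{-1}$, $\pp_s\vt\lesssim\delta$ and $e_2\pp_{x_2}\vt\lesssim\ell\bar\rho$. Outside $\Sigma$ the whole gradient is $\lesssim1$.

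Finally, on the support of $Z_0$ we have $F=\Phi_0(0)+O(r^{-1})$, and $\Phi_0(0)^{-t}\na n=e_1^0(0)\ee$ by \eqref{rest}. Hence \eqref{Zfinal} gives
$$
\na_x\vt=\bar\rho\,\varphi''(\lambda n)\chi_0(s)\,\ee+O(\bar\rho/r),
$$
which proves \eqref{thin3}.
\end{proof}

\section{Proof of Theorem \ref{main}}

The last two sections combine into the following inductive step. Its threshold $\delta_*(N)$ does not depend on the quiet state, and this allows $N$ to increase along the cascade.

\begin{prop}\label{step}
For each integer $N\ge20$ there is $\delta_*(N)\in(0,\frac1{10})$ with the following property. Let $\delta\le\delta_*(N)$, $D=\delta^{-6N^2}$ and $0\le\nu,\kappa\le\delta^{4N}$, and let $W$ be $(\delta,D)$-quiet. Then there are a state $w\in H^\infty(\R^3)$ and a number $\rho\in[\delta^{2-N},\delta^{-N}]$ such that $|\na w|\le\delta^{-N}$,
\begin{equation}\label{small}
\|\cR(W+w)-\cR(W)\|_{C^N((-\infty,0];H^N)}+\|w\|_{C^N((-\infty,-\tau];H^N)}\le\delta^{N^3},
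\end{equation}
and $\cZ_{\delta^{N+8},\rho}(W+w)$ is $(\delta^2,\rho^6D)$-quiet.
\end{prop}

We postpone the proof to the end of the section.

\begin{proof}[Proof of Theorem \ref{main}]
We place the blow-up at $t=0$. We construct states $W_n=(U_n,\Theta_n)$, numbers $A_n,L_n$ and integers $N_n$ such that
\begin{equation}\label{ind}
\cZ_{L_n,A_n}W_n\ \text{ is }(\delta_n,A_n^6)\text{-quiet},\qquad\delta_n:=A_n^{-1/N_n^2}\le\delta_*(N_n).
\end{equation}
Since $\alpha,\beta<\frac12$, we can fix $N_0\ge20$ with
\begin{equation}\label{N0}
\max(\alpha,\beta)\Big(1+\frac{10}{N_0-2}\Big)+\frac4{N_0}<\frac12 .
\end{equation}
Let $A_0$ be large and $L_0=1$. Set $U_0=0$ and
$$
\Theta_0=-A_0\delta_0^{-1}\phi_1(\delta_0^3x_1)\phi_2(\delta_0x_2).
$$
Here $\phi_1$ is even, $\phi_2$ is odd, both are Schwartz functions with spectrum in $[-\frac12,\frac12]$, and $\phi_1(0)=\phi_2'(0)=\max|\phi_1|=\max|\phi_2'|=1$. Then \eqref{ind} holds for $n=0$.

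Given $W_n$, we apply Proposition \ref{step} to $\cZ_{L_n,A_n}W_n$, with the rescaled dissipation coefficients. We obtain a number $\rho_n$ and a perturbation, which we write as $\cZ_{L_n,A_n}w_n$. Set
$$
W_{n+1}=W_n+w_n,\qquad A_{n+1}=\rho_nA_n,\qquad L_{n+1}=\delta_n^{N_n+8}L_n .
$$
Let $N_{n+1}=N_n+1$ if $A_{n+1}^{-1/(N_n+1)^2}\le\delta_*(N_n+1)$, and $N_{n+1}=N_n$ otherwise. As $A_{n+1}\le A_n^2$, we have $\delta_{n+1}\ge\delta_n^2$. So \eqref{ind} persists. Moreover
\begin{equation}\label{ratio}
L_{n+1}/L_n\ge\rho_n^{-1-10/(N_n-2)},
\end{equation}
and hence $L_n\ge A_n^{-1-10/(N_0-2)}$. By \eqref{N0}, if $A_0$ is large then at every step
$$
A_n^{-1/2}\max(\nu L_n^{-\alpha},\kappa L_n^{-\beta})\le A_n^{-4/N_0}\le\delta_n^{4N_n}.
$$
This justifies each application of the proposition.

We have $A_n\ge2^n$, and therefore $N_n\to\infty$. The times $t_n=-(\log\delta_n)^2A_n^{-1/2}$ increase to $0$, and $t_0>-\frac12$. Undoing the scaling in \eqref{small}, we get for $m\le N_n$
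$$
\|\cR(W_{n+1})-\cR(W_n)\|_{C^m([-1,0];H^m)}+\|w_n\|_{C^m([-1,t_n];H^m)}\le A_n^{C(m+1)-N_n},
$$
with an absolute constant $C$. For each $m$ this is summable in $n$. Thus $W_n$ converges in $C^\infty([-1,0);H^\infty)$ to a state $(u,\theta)$, and its residual extends to an element of $C^\infty([-1,0];H^\infty)$. We multiply $(u,\theta)$ by a smooth function of time that vanishes near $-1$ and equals $1$ on $[-\frac12,0]$, and let $(f,g)$ be the residual of the product. After a shift in time, this is a solution of \eqref{BQE} with zero data, smooth forces and $T=1$.

It remains to check \eqref{blow}. By \eqref{ind}, $|\na\Theta_n(0,t_n)|\ge A_n/2$, and $\Theta_n$ has spectrum in $|\xi|\le L_n^{-1}$. By \eqref{ratio}, $L_n\ge A_n^{-1-o(1)}$. For $0<\varepsilon<1$, Bernstein's inequality gives
$$
\|\Theta_n(t_n)\|_{C^\varepsilon}\ge c\,A_nL_n^{1-\varepsilon}\ge c\,A_n^{\varepsilon-o(1)}\to\infty .
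$$
The sum $\sum_{k\ge n}w_k(t_n)$ is bounded in $H^3$, uniformly in $n$. This proves the first claim. For $t_n\le t\le t_{n+1}$, the sum $\sum_{k>n}w_k(t)$ is likewise bounded in $H^3$, so
$$
\|\na u(t)\|_{L^\infty}\le CA_n^{1/2+1/N_n},\qquad|t|\le(\log A_n)^2A_n^{-1/2}.
$$
This proves the second claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Let $J$ be large in terms of $N$. Let $w^\sharp$ be the sum of the perturbations given by Propositions \ref{steer} and \ref{thin}. On $I$ we have $\|\cR(W+w^\sharp)-\cR(W)\|_{L^2}\lesssim\delta^J$.

\emph{Step 1: time derivatives.} We claim that, for all $j,m\ge0$,
\begin{equation}\label{crude}
\|\pp_t^j\na^mw^\sharp(t)\|_{L^2}\lesssim\delta^{-1}e^{\sigma t}(D\delta^{-N-5})^j\delta^{-(N+4)m}.
\end{equation}
Suppose that an admissible state satisfies $V\lesssim X$ and $\pp_t^j\na^mV\lesssim X^j$ for $j+m\ge1$, with $X\ge1$. By the chain rule, $X^{-j}\pp_t^j$ preserves the bounds used in Section \ref{sec:lin} for $F$, $\dot F$, $\na(\Theta\circ\Phi)$, $K^{-1}$, $B$, $\Lambda_\Phi^\alpha$ and $\Lambda_\Phi^\beta$. Suppose also that $X^{-j}\pp_t^jZ_0$ and $X^{-j}\pp_t^j(\cE(Z_0)+f)$ lie in $\cX$ for all $j$. The identity $\pp_tS=1-BS$ and induction then show that every iterate in Lemma \ref{correct} satisfies $X^{-j}\pp_t^jZ_i\in\cX$.

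These hypotheses hold with $X=D/\delta$ in Proposition \ref{steer}, by quietness and because $G_\zeta$ and its time derivatives lie in $r^{58}\cS$. They then hold with $X=D/(\delta\ell)$ in Proposition \ref{thin}. The Eulerian time derivative is the Lagrangian one minus $U\cdot\na$. It therefore costs a factor $X$ in the first case and $X\lambda$ in the second. This proves \eqref{crude}.

\emph{Step 2: smoothing.} Multiply $w^\sharp$ by a time cutoff with bounded derivatives that is supported in $I$ and equals $1$ on $[-\tau+1,\frac12]$. Then apply the space-time Fourier multiplier
$$
\chi_0(\delta^{N+5}|\xi|)\,\chi_0(D^{-1}\delta^{N+6}\xi_0),
$$
where $\xi_0$ is dual to $t$, and call the result $w$. As in Nash's iteration, this truncation makes the constants of the next step independent of the present one.

By \eqref{crude}, the change caused by the multiplier is smaller than any power of $\delta$ in every $H^k(\R^3)$. Because of the weight $e^{\sigma t}$, the same holds for the effect of the cutoff near $t=-\tau$. Hence the bound on $w$ in \eqref{small} holds. On $(-\infty,\frac12]$, the difference $\cR(W+w)-\cR(W)$ is $\lesssim\delta^J$ in $L^2$. By \eqref{crude}, its derivatives of order at most $4N$ are $\lesssim\delta^{-C}$ in $L^2$, with an exponent $C$ independent of $J$. If $J$ is large, interpolation gives the remaining bound in \eqref{small}, even on $(-\infty,\frac12]$. For small $\delta$ we also have $|w|\le\delta^{-1}$ and $|\na w|\le\delta^{-N}$.

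\emph{Step 3: the new state is quiet.} Write $W=(U,\Theta)$ and $W+w=(U_+,\Theta_+)$, and set $\rho=-\pp_2\Theta_+(0,0)$. Recall that $\na V\lesssim1$. By \eqref{thin2} and \eqref{thin3}, $\rho=\bar\rho\,(1+O(r^{-1}))$, so $\rho\in[\delta^{2-N},\delta^{-N}]$. For $|t|\le4\tau\rho^{-1/2}$ they also give
$$
|\na\Theta_+|\le2\rho,\qquad\na U_+\lesssim\delta^{7/2}\rho^{1/2},\qquad\pp_1\Theta_+\lesssim\delta^4\rho .
$$
Differentiating the temperature component of $\cR(W+w)-\cR(W)$, we find
\begin{align*}
(\pp_t+U_+\cdot\na)\na\Theta_+={}&(\pp_t+U\cdot\na)\na\Theta+(\na U)^t\na\Theta-(\na U_+)^t\na\Theta_+\\
&-\kappa\Lambda^\beta\na(\Theta_+-\Theta)+O(1).
\end{align*}
On the same time interval this is $\lesssim\delta^{7/2}\rho^{3/2}$. Since $(\log\delta^2)^2=4\tau$, the state $\cZ_{\delta^{N+8},\rho}(W+w)$ satisfies the second condition of quietness with parameter $\delta^2$.

Its spatial spectrum lies in $|\xi|\le2\delta^3\le\delta^2$. By Bernstein's inequality in time, its $j$th time derivative is bounded by
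$$
\delta^{-N-8}\big(D^{\max(j,1)}+\delta^{-1}(2D\delta^{-N-6})^j\big)\le(D\delta^{-3N})^{\max(j,1)}\le(\rho^6D)^{\max(j,1)}.
$$
This completes the proof of Proposition \ref{step}.
\end{proof}

\end{document}
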